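\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}
\begin{center}
\Large{\bf The sharp Liouville theorem for the semilinear wave equation\\
and blowup without sign or support conditions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\footnotesize
{\bf Abstract.}
We determine the powers $p>1$ for which
\[
\pa_t^2u-\Delta u=|u|^p,\qquad (x,t)\in\R^N\times\R,\quad N\ge2,
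\]
has a nontrivial weak solution, with no assumption on its sign, support or behavior at infinity. Such a solution exists if and only if $p>\min\{p_0(N),\frac{N}{N-2}\}$, where $p_0(N)$ is the Strauss exponent. The differential inequality has the same threshold. We also show that for $1<p\le p_0(N)$ every nonzero compactly supported initial datum leads to blowup forward in time, which extends John's three-dimensional theorem to all $N\ge2$. The test functions are the hypergeometric self-similar waves used by Zhou--Han and Ikeda--Sobajima, evaluated at a complex time. This makes them smooth on the whole space-time and, for suitable parameters, keeps their real parts positive outside the light cone.
\end{quote}

\section{Introduction}

Let $N\ge2$, $p>1$ and $\Box=\pa_t^2-\Delta$. We study real-valued solutions of
\begin{equation}\label{nw}
\Box u=|u|^p
\end{equation}
and of the initial value problem
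\begin{equation}\label{ivp}
\begin{cases}
\Box u(x,t)=|u(x,t)|^p, &(x,t)\in\R^N\times(0,T),\\
u(x,0)=f(x),\quad \pa_tu(x,0)=g(x), &x\in\R^N.
\end{cases}
\end{equation}
Our aim is to remove the hypotheses on the data from the blowup part of the Strauss conjecture.

For $N=3$, John \cite{John} proved that every nontrivial solution with compactly supported data blows up if $1<p<1+\sqrt2$, and that small solutions are global if $p>1+\sqrt2$. Strauss \cite{Strauss} predicted that in general the threshold is the positive root $p_0(N)$ of
\[
\gamma(N;p)=2+(N+1)p-(N-1)p^2.
\]
Global existence of small solutions above $p_0(N)$ is due to Glassey \cite{Gl2} and Georgiev--Lindblad--Sogge \cite{GLS}. Blowup was proved by Glassey \cite{Gl1} and Sideris \cite{Sid} for $p<p_0(N)$, and by Schaeffer \cite{Sch}, Yordanov--Zhang \cite{YZ} and Zhou \cite{Zhou} for $p=p_0(N)$. For lifespan estimates see Lindblad \cite{Lin}, Takamura--Wakasa \cite{TW} and the account in \cite{ISW}.

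Zhou--Han \cite{ZH} treated the critical case by means of hypergeometric solutions of the linear equation. Ikeda--Sobajima \cite{IS} developed the use of self-similar solutions of the conjugate equation as test functions in the presence of scale-invariant damping. With Wakasa \cite{ISW} they then obtained blowup for \eqref{ivp} in the whole range $1<p\le p_0(N)$ for compactly supported data with $\int g\,dx>0$. Recent work on perturbed equations, such as \cite{MNS,NP}, remains within the class of solutions supported in a cone.

These blowup results rely on compact support. When $N\ne3$ they also need a sign condition, unless the size of a fixed profile tends to zero as in \cite{Lin}. The rescaled test function method of Mitidieri--Pohozaev \cite{MP} needs no support condition, but it stops at the exponent $\frac{N+1}{N-1}$ of Kato \cite{Kato}, which is smaller than $p_0(N)$. As far as we know, the following two questions have therefore remained open.
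\begin{itemize}
\item For which $p$ does \eqref{nw} have a nontrivial solution on all of $\R^{N+1}$, if nothing is assumed at infinity?
\item Does John's theorem on arbitrary compactly supported data hold in dimensions other than three?
\end{itemize}
We answer both. First we fix the notion of solution.

\begin{definition}
Let $D\subset\R^{N+1}$ be open. A function $u\in L^p_{\rm loc}(D)$ is a \emph{weak solution} in $D$ if \eqref{nw} holds in $\mathcal D'(D)$. It is a \emph{weak supersolution} if $\Box u\ge|u|^p$ in $\mathcal D'(D)$. For $f,g\in L^1_{\rm loc}(\R^N)$, a weak solution of \eqref{ivp} is a function $u\in L^p_{\rm loc}(\R^N\times[0,T))$ such that
\[
\int_0^T\!\!\int_{\R^N}\big(u\,\Box\varphi-|u|^p\varphi\big)\,dx\,dt
=\int_{\R^N}\big(g\,\varphi(x,0)-f\,\pa_t\varphi(x,0)\big)\,dx
\]
for all $\varphi\in C_c^\infty(\R^N\times(-T,T))$.
\end{definition}

\begin{definition}
We set
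\[
p_*(N)=\min\Big\{p_0(N),\frac{N}{N-2}\Big\}=
\begin{cases}
p_0(N)&\text{if }N=2,3,\\
\frac{N}{N-2}&\text{if }N\ge4.
\end{cases}
\]
The second equality follows from $(N-2)^2\gamma(N;\frac N{N-2})=2(N-1)(N-4)$. The two exponents coincide for $N=4$, and $p_*(N)>\frac{N+1}{N-1}$ for every $N\ge2$.
\end{definition}

The main result is a Liouville theorem.

\begin{theorem}\label{main}
Let $N\ge2$.

\noindent{\bf (i)} If $1<p\le p_*(N)$, then every weak supersolution in $\R^{N+1}$ vanishes almost everywhere.

\noindent{\bf (ii)} If $p>p_*(N)$, then there are a nontrivial weak solution and a nontrivial $C^2$ supersolution in $\R^{N+1}$.
\end{theorem}

Thus for $p\le p_*(N)$ no nonzero initial datum, of any size, sign or growth, produces a solution that is global in both time directions. For compactly supported data one direction suffices, and the range extends to $p_0(N)$ in every dimension.

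\begin{theorem}\label{john}
Let $N\ge2$ and $1<p\le p_0(N)$.

\noindent{\bf (i)} If a weak supersolution in $\R^N\times(0,\infty)$ vanishes for $|x|>t+r_0$, where $r_0>0$, then it vanishes almost everywhere in $\{|x|+t>r_0\}$.

\noindent{\bf (ii)} If $(f,g)\in H^1\times L^2$ is compactly supported and $(f,g)\neq(0,0)$, then \eqref{ivp} has no solution in $C([0,\infty);H^1)\cap C^1([0,\infty);L^2)$.
\end{theorem}

The method also gives lifespan bounds that are independent of $f$ and of the behavior of $g$ at infinity. For $1<p<p_*(N)$ put
\begin{equation}\label{kappa}
\kappa=
\begin{cases}
\frac{3-p}{p-1}&\text{if }N=2,\ p\le2,\\[3pt]
\frac{\gamma(N;p)}{2p(p-1)}&\text{if }N=2,\ p>2,\text{ or }N=3,4,\\[3pt]
\frac{2}{p-1}-(N-2)&\text{if }N\ge5.
\end{cases}
\end{equation}
In each case $\kappa>0$.

\begin{theorem}\label{life}
Let $1<p\le p_*(N)$, $f,g\in L^1_{\rm loc}(\R^N)$ and $g\ge0$. Suppose that \eqref{ivp} has a weak solution. Then $T<\infty$ unless $f=g=0$. If moreover $\varepsilon=\int_{|x|\le1}g\,dx>0$, then
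\[
T\le
\begin{cases}
C(1+\varepsilon^{-1/\kappa})&\text{if }p<p_*(N),\\
\exp\big[C(1+\varepsilon^{-p(p-1)})\big]&\text{if }N=2,3,\ p=p_0(N),
\end{cases}
\]
where $C$ depends only on $N$ and $p$.
\end{theorem}

\begin{remark}
Both time directions are needed in Theorem \ref{main}, since $c(1+t)^{-2/(p-1)}$ solves \eqref{nw} for $t>0$ and a suitable $c>0$. For functions independent of $t$, the theorem contains the classical nonexistence result for $-\Delta u\ge|u|^p$ with $p\le\frac N{N-2}$ (see \cite{MP}).
\end{remark}

\begin{remark}
For $N=3$, Theorem \ref{john} is essentially due to John and Schaeffer. The idea that the source term of a global solution must vanish in a forward region is John's. His argument uses the positivity of the fundamental solution, which fails for $N\ge4$. The exponent $p_0(N)$ is optimal by \cite{John,Gl2,GLS}.
\end{remark}

\begin{remark}
For $N\ge5$ and $\frac N{N-2}<p\le p_0(N)$, the supersolution in Theorem \ref{main} {\bf (ii)} is smooth, but the solution is singular at $x=0$. We do not decide whether the equation has nontrivial \emph{smooth} solutions on $\R^{N+1}$ in this range. By Theorem \ref{john}, their data could not have compact support.
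\end{remark}

Section 2 introduces the test functions. Those of \cite{ZH,IS,ISW} live inside a light cone, which is why compact support was needed. We move their vertex to an imaginary time. Complex translation is an old way of producing smooth waves; what matters here is the sign of the result. Section 3 proves the theorems, first in the subcritical case and then in the critical cases. The summation of error terms over dyadic scales follows \cite{IS2,ISW}.

\section{Special solutions of the linear wave equation}

We write
\[
X=(x,t),\quad r=|x|,\quad \tau=\big||t|-r\big|,\quad \jb{\cdot}=(1+|\cdot|^2)^{1/2},\quad \pa=(\nabla_x,\pa_t),
\]
and set $B_R=\{X\in\R^{N+1}\,;\,|X|\le R\}$ and $A_R=B_{2R}\setminus B_R$. Let $d\omega$ be the normalized surface measure on $S^{N-1}$. Let $\rho(\theta)=c_N(1-\theta^2)^{(N-3)/2}$ be the density of $\theta=\omega_1$, extended by zero outside $(-1,1)$.

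\begin{definition}
For $G\in C^\infty(\R;\mathbb C)$ put
\[
\Phi[G](X)=\int_{S^{N-1}}G(t-x\cdot\omega)\,d\omega=\int_{-1}^1G(t-r\theta)\rho(\theta)\,d\theta .
\]
For $\beta>0$ let $\Theta_\beta=\Phi[G]$ with $G(s)=(1-is)^{-\beta}$ (principal branch).
\end{definition}

Every $\Phi[G]$ is smooth on $\R^{N+1}$ and satisfies $\Box\Phi[G]=0$. To describe the size of $\Theta_\beta$ we use the weights
\[
\lambda_\sigma(X)=
\begin{cases}
1&\text{if }\sigma<0,\\
1+\log\big(\jb X/\jb\tau\big)&\text{if }\sigma=0,\\
\big(\jb X/\jb\tau\big)^\sigma&\text{if }\sigma>0.
\end{cases}
\]
Since $\tau\le|X|$, we have $1\le\lambda_\sigma\le C\lambda_{\sigma+1}$.

\begin{lemma}\label{size}
With $\zeta=1-it$ and the Gauss hypergeometric function $F$,
\begin{equation}\label{hyp}
\Theta_\beta(X)=\zeta^{-\beta}F\Big(\frac\beta2,\frac{\beta+1}2,\frac N2;-\frac{r^2}{\zeta^2}\Big).
\end{equation}
Moreover,
\begin{equation}\label{bounds}
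|\Theta_\beta|\le C\jb X^{-\beta}\lambda_{\beta-\frac{N-1}2},\qquad
|\pa\Theta_\beta|\le C\jb X^{-\beta-1}\lambda_{\beta-\frac{N-3}2}.
\end{equation}
\end{lemma}

\begin{proof}
For small $r$, expand $(\zeta+ir\theta)^{-\beta}$ in powers of $r$. The identities
\[
\int\theta^{2k}\rho\,d\theta=\frac{(\frac12)_k}{(\frac N2)_k},\qquad
\frac{(\beta)_{2k}}{(2k)!}=\frac{(\frac\beta2)_k(\frac{\beta+1}2)_k}{(\frac12)_k\,k!}
\]
give \eqref{hyp}. Since $\re\zeta=1$, the point $z=-r^2/\zeta^2$ never lies on the cut $[1,\infty)$. Both sides are therefore real analytic in $r$, and \eqref{hyp} holds for all $r$.

The hypergeometric equation in question has exponents $\frac\beta2,\frac{\beta+1}2$ at $z=\infty$, and exponents $0$ and $d=\frac{N-1}2-\beta$ at $z=1$ (see \cite{BW}). Hence, on the cut plane, $|F|\le C|z|^{-\beta/2}$ for $|z|\ge4$. For $|z|\le4$, $|F|$ is bounded by $C$, $C(1+|\log|1-z||)$ or $C|1-z|^d$ according as $d>0$, $d=0$ or $d<0$.

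If $|z|\ge4$, then $r\approx\jb X$ and $|\Theta_\beta|\le Cr^{-\beta}$. If $|z|\le4$, then $|\zeta|\approx\jb X$ and
\[
|1-z|=\frac{\jb{t-r}\jb{t+r}}{|\zeta|^2}\approx\frac{\jb\tau}{\jb X}.
\]
This proves the first bound in \eqref{bounds}. Next, $\pa_t\Theta_\beta=i\beta\Theta_{\beta+1}$, and differentiating \eqref{hyp} gives
\[
\nabla_x\Theta_\beta=-\frac{\beta(\beta+1)}N\,x\,\zeta^{-\beta-2}F\Big(\frac{\beta+2}2,\frac{\beta+3}2,\frac{N+2}2;-\frac{r^2}{\zeta^2}\Big).
\]
The second bound follows from the first, applied with $(\beta+1,N)$ and with $(\beta+2,N+2)$ in place of $(\beta,N)$.
\end{proof}

Formula \eqref{hyp} shows that $\Theta_\beta$ is a constant multiple of the self-similar wave of \cite{ZH,IS}, taken at time $t+i$. We now examine its sign. Put
\[
\Omega=\{X\in\R^{N+1}\,;\,|t|\le\jb x/2\},
\]
and note that $\jb\tau\approx\jb x\approx\jb X$ on $\Omega$.

\begin{lemma}\label{sign}
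{\bf (i)} If $0<\beta<1$, then $\re\Theta_\beta\ge c\jb X^{-\beta}$ on $\R^{N+1}$. Also $\re\Theta_1>0$ on $\R^{N+1}$.

\noindent{\bf (ii)} For every $\beta>0$ we have $\re(e^{-i\pi\beta/2}\Theta_\beta)\ge c\jb X^{-\beta}$ on $\{t\ge r+\beta\}$.

\noindent{\bf (iii)} Let $N\ge4$. Then $t\im\Theta_1\ge0$ on $\R^{N+1}$, and
\[
\re\Theta_1\ge c\jb X^{-1}\ \text{ on }\Omega,\qquad
|\im\Theta_1|\ge c\jb X^{-1}\ \text{ on }\R^{N+1}\setminus\Omega.
\]
\end{lemma}

\begin{proof}
Let $s=t-r\theta$. Then $|s|\le\sqrt2|X|$ and $(1-is)^{-\beta}=\jb s^{-\beta}e^{i\beta\arctan s}$. This gives {\bf (i)}. In {\bf (ii)} we have $s\ge\beta$, so that $|\beta\arctan s-\frac{\pi\beta}2|\le\beta/s\le1$, and the claim follows.

For {\bf (iii)} we use $(1-is)^{-1}=(1+is)/(1+s^2)$. Let $X\in\Omega$ with $r\ge2$. Then $|t|\le\frac35r$, so the interval $\{\theta\,;\,|s|\le\frac12\}$, whose length is $1/r$, lies in $[-\frac{17}{20},\frac{17}{20}]$. Thus $\re\Theta_1\ge c/r$. The part of $\Omega$ with $r\le2$ is compact, and there {\bf (i)} suffices.

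The function $\im\Theta_1$ is odd in $t$. For $t\ge0$ and $r>0$,
\begin{equation}\label{imag}
\im\Theta_1=\frac1r\int_0^\infty\frac{s}{1+s^2}\Big[\rho\Big(\frac{t-s}r\Big)-\rho\Big(\frac{t+s}r\Big)\Big]ds .
\end{equation}
The integrand is nonnegative, because $\rho$ is even and decreasing on $[0,1]$. Now let $t>\jb x/2$, so that $t>\frac12$ and $t>\frac r2$. If $t\ge2r$, then $t-r\theta\in[\frac t2,\frac{3t}2]$ for all $\theta\in[-1,1]$, and hence $\im\Theta_1\ge c/t$. If $t<2r$, restrict the integral in \eqref{imag} to $s\in[t-\frac r4,t]$. There the bracket is at least $\rho(\frac14)-\rho(\frac34)>0$, and $s/(1+s^2)\ge c/r$. Hence $\im\Theta_1\ge c/r$.
\end{proof}

\begin{definition}
With $p'=\frac p{p-1}$, set
\[
b=N+1-2p',\qquad \beta_0=\frac{N-1}2-\frac1p .
\]
Fix $\chi_0\in C_c^\infty(\R^{N+1};[0,1])$ equal to $1$ on $B_1$ and supported in $B_2$, and fix an integer $m\ge2p'$. Put $\chi_R(X)=\chi_0(X/R)^m$.
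\end{definition}

A direct computation gives
\begin{equation}\label{exps}
\frac{N+1}{p'}-2=\frac b{p'},\qquad
\beta_0-b=\frac{\gamma(N;p)}{2p(p-1)},\qquad
1-b=\frac2{p-1}-(N-2).
\end{equation}
In particular, $p\le p_*(N)$ if and only if $b\le\min\{\beta_0,1\}$.

\begin{lemma}\label{error}
Let $\beta>0$, $R\ge2$, $u\in L^p(A_R)$ and
\begin{equation}\label{defa}
a(R)=R^{-b}\int_{A_R}|u|^p\,dX .
\end{equation}
Then $\Box(\chi_R\Theta_\beta)$ vanishes outside $A_R$, and
\[
\int_{A_R}|u|\,|\Box(\chi_R\Theta_\beta)|\,dX\le C\,a(R)^{1/p}\times
\begin{cases}
R^{b-\beta}&\text{if }\beta<\beta_0,\\
R^{b-\beta_0}(\log R)^{1/p'}&\text{if }\beta=\beta_0,\\
R^{b-\beta_0}&\text{if }\beta>\beta_0,
\end{cases}
\]
with $C=C(N,p,\beta)$. The same holds for $\Theta_\beta(x/y,(t+t_1)/y)$, where $y\ge1$ and $t_1\in\R$, with a constant that also depends on $y$ and $t_1$.
\end{lemma}

\begin{proof}
Put $\sigma=\beta-\frac{N-3}2=\beta-\beta_0+\frac1{p'}$. Since $\Box\Theta_\beta=0$, \eqref{bounds} yields
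\[
|\Box(\chi_R\Theta_\beta)|\le C\big(R^{-2}|\Theta_\beta|+R^{-1}|\pa\Theta_\beta|\big)\le CR^{-\beta-2}\lambda_\sigma
\quad\text{on }A_R.
\]
For $h\ge0$ we have $\int_{A_R}h(\tau)\,dX\le CR^N\int_0^{2R}h(\tau)\,d\tau$. Hence $\int_{A_R}\lambda_\sigma^{p'}dX$ is at most $CR^{N+1}$, $CR^{N+1}\log R$ or $CR^{N+\sigma p'}$ according as $\sigma p'<1$, $\sigma p'=1$ or $\sigma p'>1$. These are the three cases in the statement. H\"older's inequality and \eqref{exps} give the estimate. A fixed dilation or time translation changes $\jb X$ and $\jb\tau$ only by bounded factors, which proves the last assertion.
\end{proof}

\section{Proof of the Liouville theorem and blowup phenomena}

\subsection{Preliminaries}

If $u$ is a weak supersolution in $D$, then $\mu=\Box u$ is a nonnegative Radon measure, and
\begin{equation}\label{weak}
|u|^p\,dX\le d\mu,\qquad \int\varphi\,d\mu=\int u\,\Box\varphi\,dX\quad\text{for }\varphi\in C_c^\infty(D).
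\end{equation}
We keep the notation \eqref{defa}. The following estimate is the standard one from \cite{MP}.

\begin{lemma}\label{univ}
If $u$ is a weak supersolution in a neighborhood of $B_{2R}$, then $\mu(B_R)\le CR^b$ with $C=C(N,p)$. Consequently $a(R)\le C$ if $u$ is a weak supersolution in a neighborhood of $B_{4R}$.
\end{lemma}

\begin{proof}
Since $m-2\ge m/p$, we have $|\Box\chi_R|\le CR^{-2}\chi_R^{1/p}$. By \eqref{weak}, H\"older's inequality and \eqref{exps},
\[
\int\chi_R\,d\mu\le CR^{b/p'}\Big(\int\chi_R\,d\mu\Big)^{1/p}.
\]
The left side is finite, so it is at most $CR^b$.
\end{proof}

Except when $N\ge4$ and $p=p_*(N)$, Theorem \ref{main} {\bf (i)} will follow from a local estimate.

\begin{proposition}\label{local}
There are constants $T_0$ and $C$, depending only on $N$ and $p$, such that every weak supersolution in $\{|X|<T\}$ with $T\ge T_0$ satisfies
\[
\mu(B_1)\le
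\begin{cases}
CT^{-\kappa}&\text{if }1<p<p_*(N),\\
C(\log T)^{-\frac1{p(p-1)}}&\text{if }N=2,3,\ p=p_0(N).
\end{cases}
\]
\end{proposition}

\subsection{Proof of Proposition \ref{local} in the subcritical case $p<p_*(N)$}

\begin{proof}
Let $R=T/5\ge2$. If $N=2$ and $p\le2$, then $\kappa=-b$ and Lemma \ref{univ} gives the result.

In the remaining cases with $N\le4$ we have $0<\beta_0<1$, and we choose $\beta\in(\beta_0,1)$. For $N\ge5$ we have $\beta_0>1$, and we choose $\beta=1$. By Lemma \ref{sign} {\bf (i)}, $\re\Theta_\beta$ is positive on $\R^{N+1}$. Taking $\varphi=\chi_R\re\Theta_\beta$ in \eqref{weak} and using Lemma \ref{error}, we obtain
\begin{equation}\label{first}
\mu(B_1)\le C\int\chi_R\re\Theta_\beta\,d\mu\le C\,a(R)^{1/p}R^{\,b-\min\{\beta_0,1\}}.
\end{equation}
The exponent of $R$ equals $-\kappa$ by \eqref{kappa} and \eqref{exps}, and $a(R)\le C$ by Lemma \ref{univ}.
\end{proof}

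\subsection{Proof of Proposition \ref{local} in the critical case $N=2,3$}

\begin{proof}
Here $b=\beta_0\in(0,1)$. We may assume that $M=\mu(B_1)>0$. Let $K$ be the largest integer with $2^{2K+2}<T$. For large $T_0$ we have $K\ge2$ and $K\approx\log T$. For $1\le k\le2K$ put
\[
a_k=a(2^k),\qquad Y_k=\sum_{j=1}^{k-1}a_j .
\]
The derivation of \eqref{first} with $\beta\in(\beta_0,1)$ is still valid. Together with Lemma \ref{univ} it gives
\[
cM^p\le a_k\le C,\qquad\text{and hence}\qquad Y_K\ge cM^pK.
\]
Next take $\beta=\beta_0$ and $R=2^k$. By Lemma \ref{sign} {\bf (i)}, \eqref{weak} and Lemma \ref{error},
\[
Y_k\le C\int_{B_R}\jb X^{-b}\,d\mu\le C\int\chi_R\re\Theta_{\beta_0}\,d\mu\le Ck^{1/p'}a_k^{1/p}.
\]
Since $a_k\le Ca_k^{1/p}$, the same bound holds for $Y_{k+1}=Y_k+a_k$. For $K\le k<2K$ it follows that
\[
Y_k^{1-p}-Y_{k+1}^{1-p}\ge(p-1)\frac{a_k}{Y_{k+1}^p}\ge ck^{1-p}.
\]
Summing over these $k$, we find $cK^{2-p}\le Y_K^{1-p}\le C(M^pK)^{1-p}$. Thus $K\le CM^{-p(p-1)}$, which is the assertion.
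\end{proof}

\subsection{The critical case $N\ge4$}

In this subsection $N\ge4$, $p=\frac N{N-2}$, and $u$ is a weak supersolution in $\R^{N+1}$. Then $b=1$, while $\beta_0=1$ if $N=4$ and $\beta_0>1$ if $N\ge5$. The natural test function is $\Theta_1$, but its real part is too small inside the light cone. We therefore use its imaginary part as well.

\begin{lemma}\label{upper}
For $R\ge2$ we have $\displaystyle\int_{B_R}\jb X^{-1}d\mu\le C(\log R)^{1-1/p^2}$.
\end{lemma}

\begin{proof}
Lemmas \ref{error} and \ref{univ} give
\begin{equation}\label{theta1}
\int|u|\,|\Box(\chi_R\Theta_1)|\,dX\le C(\log R)^{1/p'}.
\end{equation}
We test with $\chi_R\re\Theta_1\ge0$ and use Lemma \ref{sign} {\bf (iii)} to get
\begin{equation}\label{ext}
\int_{B_R\cap\Omega}\jb X^{-1}d\mu\le C(\log R)^{1/p'}.
\end{equation}

Let $\eta_0\in C^\infty(\R)$ be odd and nondecreasing, with $\eta_0=1$ on $[\frac12,\infty)$. Put $\eta=\eta_0(t/\jb x)$ and $\psi=\chi_R\im\Theta_1$. By Lemma \ref{sign} {\bf (iii)}, $\eta\psi\ge0$ everywhere, and $\eta\psi\ge c\jb X^{-1}$ on $B_R\setminus\Omega$. The derivatives of $\eta$ are supported in $\Omega$. There we have $|\pa^k\eta|\le C\jb X^{-k}$ for $k=1,2$ and, by \eqref{bounds}, $|\pa^k\psi|\le C\jb X^{-1-k}$ for $k=0,1$. Therefore
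\[
|\Box(\eta\psi)|\le|\Box\psi|+C\jb X^{-3}\mathbf 1_{B_{2R}\cap\Omega}.
\]
Since $(3-\frac1p)p'=2p'+1=N+1$, H\"older's inequality and \eqref{ext} yield
\begin{align*}
\int_{B_{2R}\cap\Omega}\frac{|u|}{\jb X^3}\,dX
&\le\Big(\int_{B_{2R}\cap\Omega}\frac{|u|^p}{\jb X}\,dX\Big)^{1/p}\Big(\int_{B_{2R}}\frac{dX}{\jb X^{N+1}}\Big)^{1/p'}\\
&\le C(\log R)^{\frac1{pp'}+\frac1{p'}}=C(\log R)^{1-1/p^2}.
\end{align*}
Testing with $\eta\psi$ and using \eqref{theta1}, we obtain the desired bound on $B_R\setminus\Omega$. Adding \eqref{ext} completes the proof.
\end{proof}

\begin{lemma}\label{lower}
If $\mu\ne0$, then there is $c>0$ such that $\mu(B_R)\ge cR$ for all large $R$.
\end{lemma}

\begin{proof}
Since $\re\Theta_1>0$, there are $R_1\ge2$ and $c_0>0$ with $\int_{B_{R_1}}\re\Theta_1\,d\mu=c_0$. If $\liminf_{R\to\infty}a(R)>0$, the claim follows from $\mu(B_{2R})\ge R\,a(R)$. This is always the case for $N\ge5$, because Lemma \ref{error} then gives $c_0\le Ca(R)^{1/p}$ for $R\ge R_1$.

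It remains to treat the case where $N=4$ and $a(R_j)\to0$ for some sequence $R_j\to\infty$. For $y\ge1$ set
\[
\Theta_{\beta,y}(X)=y^{-\beta}\Theta_\beta(X/y)=\int_{S^3}\big(y-i(t-x\cdot\omega)\big)^{-\beta}d\omega .
\]
By \eqref{bounds} we have $|\Theta_2|\le C\jb X^{-3/2}$, and hence
\begin{equation}\label{theta2}
|\Theta_{2,y}|\le Cy^{-1/2}\jb X^{-3/2}.
\end{equation}
The right side is $\mu$-integrable, since $\mu(B_R)\le CR$. As $2>\beta_0=b$, Lemma \ref{error} shows that $|\int\chi_{R_j}\Theta_{2,y}\,d\mu|\le C_y\,a(R_j)^{1/2}\to0$. Thus $\int\Theta_{2,y}\,d\mu=0$ for every $y\ge1$.

For $L\ge R_1$ consider
\[
\psi_L=\re(\Theta_1-\Theta_{1,L})=\re\int_1^L\Theta_{2,y}\,dy .
\]
Fubini's theorem gives $\int\psi_L\,d\mu=0$. On $B_L$ we use $\psi_L\ge\re\Theta_1-L^{-1}$. Outside $B_L$ we use $|\psi_L|\le CL^{1/2}|X|^{-3/2}$, which follows from \eqref{theta2}. For any $\Lambda\ge1$ we obtain
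\[
c_0\le\frac{\mu(B_L)}L+CL^{1/2}\int_{|X|>L}|X|^{-3/2}d\mu
\le C\,\frac{\mu(B_{\Lambda L})}L+C\Lambda^{-1/2}.
\]
In the last step the region $|X|>\Lambda L$ was estimated dyadically by means of $\mu(B_R)\le CR$. Fix $\Lambda$ so that the last term is at most $c_0/2$. Then $\mu(B_{\Lambda L})\ge cL$ for all $L\ge R_1$.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{life}}

\begin{proof}[Proof of Theorem \ref{main}]
{\bf (i)} If $p<p_*(N)$, or if $N=2,3$ and $p=p_0(N)$, let $T\to\infty$ in Proposition \ref{local}. By translation invariance, $\mu$ vanishes on every unit ball.

Now let $N\ge4$ and $p=p_*(N)$, and suppose that $\mu\neq0$. By Fubini's theorem and Lemma \ref{lower},
\[
\int_{B_R}\jb X^{-1}d\mu\ge\int_0^R\mu(B_s)\,s\jb s^{-3}\,ds\ge c\log R
\]
for large $R$. This contradicts Lemma \ref{upper}. So $\mu=0$ in all cases, and $u=0$ by \eqref{weak}.

{\bf (ii)} For $N=2,3$ and $p>p_0(N)$, sufficiently small data in $C_c^\infty$ give a $C^2$ solution for all $t\ge0$, by \cite{Gl2} and \cite{John} respectively. Applying this to $(f,g)$ and to $(f,-g)$, we obtain a nontrivial $C^2$ solution on $\R^{N+1}$.

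For $N\ge4$ and $p>\frac N{N-2}$, put $\alpha=\frac2{p-1}<N-2$ and define $c>0$ by $c^{p-1}=\alpha(N-2-\alpha)$. Since $\alpha p=\alpha+2<N$, the stationary function $c|x|^{-\alpha}$ belongs to $L^p_{\rm loc}$ and is a weak solution. The function $c\jb x^{-\alpha}$ is a smooth supersolution, because $-\Delta\jb x^{-\alpha}\ge\alpha(N-2-\alpha)\jb x^{-\alpha-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{life}]
Put $\tilde u(x,t)=u(x,|t|)$. Using the test function $\varphi(x,t)+\varphi(x,-t)$ in the weak formulation, we find
\[
\Box\tilde u=|\tilde u|^p+2g(x)\delta(t)\quad\text{in }\R^N\times(-T,T).
\]
Thus $\tilde u$ is a weak supersolution with $\mu(B_1)\ge2\varepsilon$. If $T=\infty$, then $u=0$ by Theorem \ref{main}, and the weak formulation gives $f=g=0$. The bounds on $T$ follow from Proposition \ref{local}.
\end{proof}

\subsection{Proof of Theorem \ref{john}}

\begin{proof}[Proof of {\bf (i)}]
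Here $b\le\beta_0$. We extend $u$ by zero to $t\le0$, and let $\mu=\Box u$ on $\{t>0\}$. For large $R$, the set $A_R\cap\supp u$ lies in $\{t\ge R/2\}$. It can be covered by a bounded number of balls of radius $R/8$ centered in that half-space. Applying Lemma \ref{univ} to these balls, we get $a(R)\le C$ for large $R$.

Suppose that $\supp\mu$ contains a point $X_0=(x_0,t_0)$ with $t_0>0$ and $t_0+|x_0|>r_0$. Choose $\delta>0$ such that $t_0>2\delta$ and $t_0+|x_0|>r_0+4\delta$. Let $\vartheta(t)$ be smooth, with $0\le\vartheta\le1$, $\vartheta=0$ for $t\le\delta$ and $\vartheta=1$ for $t\ge2\delta$. Then
\begin{equation}\label{cut}
\int\vartheta\varphi\,d\mu+\langle h,\varphi\rangle=\int\vartheta u\,\Box\varphi\,dX
\quad\text{for }\varphi\in C_c^\infty(\R^{N+1}),
\end{equation}
where the distribution $h=2\vartheta'\pa_tu+\vartheta''u$ is supported in the compact set $\{\delta\le t\le2\delta,\ |x|\le r_0+2\delta\}$.

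Take $G\in C_c^\infty(\R)$ with $G\ge0$, $G(t_0+|x_0|)>0$ and $\supp G\subset(r_0+4\delta,\ell)$ for some $\ell$. Then $\Phi[G]\ge0$ and $\Phi[G](X_0)>0$. Moreover $\Phi[G]$ vanishes near $\supp h$, since $t-x\cdot\omega\le r_0+4\delta$ on $\supp h$.

On $\supp u$ we have $t-r\ge-r_0$. There, the inequality $t-r\theta\le\ell$ forces $t-r\le\ell$ and $1-\theta\le(\ell+r_0)/r$. The corresponding spherical cap has measure $O(r^{-(N-1)/2})$. For large $R$ we conclude that
\[
|\Box(\chi_R\Phi[G])|\le CR^{-\frac{N+1}2}\,\mathbf 1_{A_R\cap\{-r_0\le t-r\le\ell\}}\quad\text{on }\supp u .
\]
The set on the right has measure $O(R^N)$, and $\frac N{p'}-\frac{N+1}2=\frac b{p'}-\beta_0$. Hence \eqref{cut} and H\"older's inequality give
\begin{equation}\label{rad}
0<c\le\int\vartheta\chi_R\Phi[G]\,d\mu\le C\,a(R)^{1/p}R^{b-\beta_0}
\end{equation}
for all large $R$, with $c$ and $C$ independent of $R$. If $p<p_0(N)$, then $b<\beta_0$ and this is a contradiction.

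Let $p=p_0(N)$, so that $b=\beta_0>0$. Then \eqref{rad} shows that $a(R)\ge c>0$ for all large $R$. Put
\[
\Psi(x,t)=\re\big(e^{-i\pi b/2}\Theta_b(x,t+r_0+b)\big).
\]
By Lemma \ref{sign} {\bf (ii)}, $\Psi\ge c\jb X^{-b}$ on $\supp u$. We sum the lower bound for $a$ over dyadic radii, and then apply \eqref{cut} with $\varphi=\chi_R\Psi$ and Lemma \ref{error}. For large $R$ this gives
\[
c\log R\le\int\vartheta\chi_R\Psi\,d\mu\le|\langle h,\Psi\rangle|+C(\log R)^{1/p'},
\]
which is again impossible. Therefore $\mu$, and with it $u$, vanishes in $\{t>0,\ |x|+t>r_0\}$.
\end{proof}

\begin{proof}[Proof of {\bf (ii)}]
Let $E_+$ and $E_-$ be the forward and backward fundamental solutions of $\Box$, and let $q=\frac{2(N+1)}{N-1}$. We use the estimate of Strichartz \cite{Str} (see also \cite{LS}):
\[
\|E_\pm*H\|_{L^q(\R^{N+1})}\le C\|H\|_{L^{q'}(\R^{N+1})}.
\]
Since $p_0(N)<\frac{N+3}{N-1}$, we have $pq'\le q$. Suppose that $u$ is a global solution in the stated class and that the data vanish for $|x|>r_0$. By the Sobolev embedding, $u\in L^q_{\rm loc}(\R^N\times[0,\infty))$.

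Let $\mathcal K\subset\{t\ge0\}$ be a backward light cone whose base does not meet $\{|x|\le r_0\}$. In $\mathcal K$ we have $u=E_+*(|u|^p\mathbf 1_{\mathcal K})$. By the Strichartz and H\"older inequalities, the continuous function $y(s)=\|u\|_{L^q(\mathcal K\cap\{t<s\})}$ satisfies $y\le Cy^p$. As $y(0)=0$, it vanishes identically. Hence $u=0$ for $|x|>t+r_0$.

By {\bf (i)}, $u$ is then supported in the bounded set $\{|x|+t\le r_0\}$. For each $s>0$ we therefore have $u=E_-*(|u|^p\mathbf 1_{\{t>s\}})$ in $\{t>s\}$. The continuous function $\tilde y(s)=\|u\|_{L^q(\{t>s\})}$ satisfies $\tilde y\le C\tilde y^p$ and $\tilde y(r_0)=0$, so it also vanishes identically. Thus $u=0$ and $(f,g)=(0,0)$, contrary to the assumption.
\end{proof}

\end{document}
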